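\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thm2}{Theorem}
\newtheorem{cor2}[thm2]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{defi2}[thm2]{Definition}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\B}{\mathbb{B}}
\newcommand{\Af}{\mathbb{A}_f}\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Spec}{\mathrm{Spec}\,}\newcommand{\Spa}{\mathrm{Spa}\,}
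\newcommand{\Lie}{\mathrm{Lie}\,}\newcommand{\der}{\mathrm{der}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\git}{/\!/}

\title{Specialization from the ordinary locus and independence of $\ell$ on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G35, 14G45, 11F80}
\begin{document}
\begin{abstract}
We show that the Galois representations attached to a point of an arbitrary Shimura variety are compatible at every prime, including the primes where no integral model is known. The semisimple conjugacy class of a Weil group element is rational and independent of $\ell$, also for $\ell=p$. For $\ell\neq p$ the Weil--Deligne representations satisfy weight-monodromy. We also obtain a N\'eron--Ogg--Shafarevich criterion. The proof replaces the missing specialization map by a disc joining the point to the ordinary locus.
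\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
The work of Scholze--Weinstein \cite{SW}, Gleason \cite{Gle} and Pappas--Rapoport \cite{PR} predicts how a Shimura variety reduces modulo $p$. The points that specialize to a given closed point should form a tubular neighborhood in a moduli space of $p$-adic shtukas. One reason to want such a specialization map is to control the Galois representations attached to points. Deligne expects these to come from motives, so they should form compatible systems. For Shimura varieties that are not of abelian type, such as those of type $E_6$ and $E_7$, no motives are available. Canonical models \cite{BST,MY} and compatibility \cite{KP,HKKP,Pat} have been established for them only away from a finite set of primes, which depends on the variety and is not explicit.

Here we prove compatibility at all primes, without constructing an integral model. There are three steps.
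\begin{enumerate}
\item We prove a maximum principle for the Hodge--Tate period map.
\item We use it to show that suitable discs in Gleason's tubular neighborhoods map to the Shimura variety.
\item We transport compatibility along these discs, from special points to arbitrary points.
\end{enumerate}

We now state the results. Let $(G,X)$ be a Shimura datum such that the rational points of the center of $G$ are discrete in its finite adelic points. This is no restriction, since the canonical local systems only involve the largest quotient of $G$ with this property. Let $S_K$ be the Shimura variety of level $K$.

\begin{defi2}
A compact subgroup of $G(\Af)$ is \emph{small at a prime $\ell$} if all eigenvalues $\alpha$ of the $\ell$-components of its elements, in a faithful representation, satisfy $|\alpha-1|_\ell<|\ell|_\ell^{1/(\ell-1)}$. It is \emph{small} if it is small at some prime.
\end{defi2}

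Small levels are neat, and principal levels $N\geq 3$ are small. Let $K$ be small, let $L$ be a finite extension of $\Qp$ containing the reflex field, and let $x\in S_K(L)$. The fiber of the Shimura tower over $x$ gives representations $\rho_{x,\ell}:\Gal_L\to G(\Q_\ell)$, and $\rho_{x,p}$ is de Rham \cite{LZ}. For every prime $\ell$ and every algebraic representation $V$ of $G$ we get a Weil--Deligne representation $\WD_\ell(x,V)$. The traces of an element $w$ of the Weil group $W_L$ define a semisimple class $c_\ell(x,w)\in (G\git G)(\overline{\Q}_\ell)$.

\begin{thm2}\label{thm:A}
For every $w\in W_L$ there is $c(x,w)\in (G\git G)(\Q)$ such that $c_\ell(x,w)=c(x,w)$ for all primes $\ell$, including $\ell=p$.
\end{thm2}

\begin{thm2}\label{thm:B}
Let $\ell\neq p$ and let $V$ be irreducible of weight $k$. Then $\WD_\ell(x,V)$ is pure of weight $k$: the $i$-th graded piece of its monodromy filtration has Frobenius weight $k+i$. Consequently its Frobenius-semisimplification, monodromy operator included, does not depend on $\ell\neq p$.
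\end{thm2}

\begin{thm2}\label{thm:C}
If $\rho_{x,\ell}$ is unramified for one $\ell\neq p$, then it is unramified for all $\ell\neq p$ and $\rho_{x,p}$ is crystalline. If $S_K$ is proper and $K$ is small at a prime other than $p$, this holds for every $x$.
\end{thm2}

\begin{cor2}
For a point of $S_K$ over a number field and a representation $V$ of $G$, the attached Galois representations form a strictly compatible system, with no finite place excluded. They are pure at every place not dividing $\ell$.
\end{cor2}

Nothing is assumed about $p$, about the ramification of $G$ at $p$, or about the level at $p$. For abelian varieties, results of this kind are due to Noot \cite{Noot} and to Kisin--Zhou \cite{KZ1,KZ2}. For pre-abelian type, the locus of potentially good reduction was studied by Imai--Mieda \cite{IM}. Beyond these cases the closest work is that of Klevdal--Patrikis \cite{KP}, Huryn--Kedlaya--Klevdal--Patrikis \cite{HKKP} and Patrikis \cite{Pat}. It treats unramified Frobenius classes at the primes where one can spread out.

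We do not prove that Frobenius is semisimple. When the $\ell$-adic monodromy is nonzero, we do not determine the monodromy operator for $\ell=p$. The assertions about $\ell=p$ use the recent preprints \cite{DMY,GY}; the assertions about $\ell\neq p$ do not.

The last step of the proof follows Kisin and Zhou. They join a point of the special fiber to the ordinary locus by a curve, lift ordinary points to special points, and apply the theory of compatible systems over function fields. Our task is to find such a curve when there is no special fiber. After enlarging $G$, we deform the Breuil--Kisin module of $x$ over $A=O_L[[t]]$ so that it becomes generically ordinary. The formulas are modeled on Faltings' universal deformation \cite{Fal} and on the splitting models of \cite{PRs}. The Kodaira--Spencer isomorphism turns this deformation into a formal arc in $S_K$, and we must show that the arc is given by bounded power series. Near the ordinary locus this follows from a Hecke operator at $p$, which plays the role of Frobenius in Dwork's analytic continuation. The maximum principle carries the bound from the boundary of the disc to its center. The result is a morphism
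\[
\Spec A[1/p]\longrightarrow S_K
\]
through $x$ whose Gauss point is ordinary (Theorem \ref{thm:disc}). Popescu's theorem then provides the curve.

The sections are arranged as follows.
\begin{enumerate}[I)]
\item The first section recalls period maps and boundary charts, and studies limits of points.
\item The second section proves a local uniformization theorem with a uniform radius.
\item The third section proves the maximum principle.
\item The fourth section treats ordinary points.
\item The fifth section constructs the disc.
\item The sixth section proves Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}.
\end{enumerate}

\section{Shimura varieties and their local systems}
\subsection{Terminology and conventions}
Let $C$ be the completion of $\overline{\Q}_p$, and let $C'$ denote any complete algebraically closed extension of $C$. We fix $\overline{\Q}_p\cong\mathbb{C}$. The letter $L$ denotes a finite extension of $\Qp$ containing the reflex field, with inertia group $I_L$. For a rigid space or diamond $Y$ we write $|Y|$ for its Berkovich space, and open neighborhoods refer to this topology. We write $\xi$ for a generator of the kernel of $\theta:\Ainf\to O_C$, and $\varphi$ for Frobenius.

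Let $G(\Af)$ act on the left on $\Sh=\varprojlim S_K$. It is convenient not to fix a level.

\begin{defi}
An \emph{$L$-point} is a pair $x=(\tilde x,\rho)$, where $\tilde x\in\Sh(\overline L)$ and $\rho:\Gal_L\to G(\Af)$ is a continuous homomorphism with $\sigma\tilde x=\rho(\sigma)^{-1}\tilde x$. We say that $x$ is
\begin{enumerate}
\item \emph{compatible} if it satisfies the conclusion of Theorem \ref{thm:A};
\item \emph{good} if $\rho_\ell(I_L)$ is finite for some $\ell\neq p$.
\end{enumerate}
\end{defi}

For $g\in G(\Af)$ we have the $L$-point $gx=(g\tilde x,g\rho g^{-1})$. If $K$ is neat and normalized by $\rho(\Gal_L)$, twisting by $\rho$ gives an $L$-form $S_K^\rho$ of $S_K$. Its $L'$-points come from the $L'$-points $(\tilde x',\rho')$ with $\rho'\equiv\rho$ modulo $K$. We normalize canonical models so that Hodge weights and Frobenius weights have the same sign.

\begin{lem}\label{lem:CM}
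Let $x$ be an $L$-point with $\tilde x=[h,a]$. Suppose that the Mumford--Tate group of $h$ is a torus $T$ and that $\mu_h$ is defined over $L$. Then $x$ is compatible, and for every $\ell$ the representations $\WD_\ell(x,V)$ are pure with zero monodromy operator.
\end{lem}
\begin{proof}
Let $r:W_L\to L^\times\to T(\Qp)$ be the Artin map followed by the reflex norm. By the reciprocity law $a\rho(w)a^{-1}=\gamma_w r(w)$, where $\gamma_w\in G(\Q)$ fixes $h$ and so centralizes $T$. The map $\gamma$ is a homomorphism, trivial on an open subgroup of $I_L$. It gives the Weil--Deligne representation for $\ell\neq p$. It also does for $\ell=p$, by the classical computation of $D_{\mathrm{pst}}$ for locally algebraic characters. Purity is the Shimura--Taniyama formula.
\end{proof}

\subsection{Recollections on period maps}
Fix a neat $K=K_pK^p$ and put $S=S_K$, $d=\dim S$. Let $S^*$ be the minimal compactification. Let $\overline S$ be a smooth projective toroidal compactification with strict normal crossings boundary. We write $S_\infty$, $S^*_\infty$, $\overline S_\infty$ for the diamonds over $C$ obtained by passing to the limit over the levels at $p$.

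Let $\cP_\dR$ be the canonical extension to $\overline S$ of the standard $G$-torsor, with its Hodge filtration and its logarithmic connection. We write $V_\dR$ for the associated vector bundles. With $\mathfrak g=\Lie G^\der$, the Kodaira--Spencer map
\[
T_{\overline S}(-\log)\longrightarrow \mathfrak g_\dR/\Fil^0
\]
is an isomorphism. A power of $\omega=\det\Omega^1_{\overline S}(\log)$ descends to an ample bundle on $S^*$. The $p$-adic local system on $S$ is de Rham, with associated filtered connection $\cP_\dR$ \cite{LZ,DLLZ}.

Let $\Fl$ be the minuscule Schubert cell of the $B^+_\dR$-Grassmannian determined by $X$. It is a flag variety. A point $y\in\Fl$ is a lattice $\Xi_y$, and it defines a modification $\cE_y$ of the trivial $G$-bundle on the Fargues--Fontaine curve. The fiber $\cP_y$ of $\cE_y$ at $\infty$ carries a Hodge filtration. The logarithmic de Rham comparison gives the Hodge--Tate period map \cite{DLLZ,RC}
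\[
\pi:\overline S_\infty\longrightarrow \Fl,\qquad \pi^*(\cP,\Fil)=(\cP_\dR,\Fil).
\]
It is equivariant for $K_p$ and for Galois, and on $S_\infty$ for $G(\Qp)$. The bundle $\omega$ is the pullback of the anticanonical bundle of $\Fl$.

Let $\cF\to\Fl$ be the bundle of filtrations on $\cP$ of the Hodge type. It has a \emph{Hodge section}. A point of $\cF$ defines a modification of $\cE$, and is \emph{admissible} if this modification is geometrically trivial. The admissible locus is open and carries a $G(\Qp)$-torsor. Let $\cM\to\cF$ be the space of reductions of this torsor to $K_p$. This map is \'etale and separated, and has a canonical section over the Hodge section. The fiber $\cM_y$ is a local Shimura variety with a base point \cite[Lectures 23--24]{SW}. It classifies points $y'$ of $[\Fl/K_p]$ with an isomorphism $\cE_{y'}\cong\cE_y$. The \emph{period map} of a morphism to $\cM_y$ is its composite with $\cM_y\to\cF_y$.

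\begin{defi}
Let $\tilde x\in S_\infty(C')$ lie over $x\in S(C')$, and let $y=\pi(\tilde x)$. Let $(D,0)$ be a pointed connected smooth rigid space over $C'$ and let $m:D\to\cM_y$ be a pointed map. A map $\psi:D\to S_{C'}$ with $\psi(0)=x$ \emph{realizes} $m$ if the following holds. The two induced maps $D\to[\Fl/K_p]$ are isomorphic, by an isomorphism which is the identity at $0$, and the resulting trivialization $\psi^*\cP_\dR\cong\cP_y$ is horizontal.
\end{defi}

\begin{pro}[Shimizu]\label{pro:shimizu}
Let $D=\Spa L\langle T_1^{\pm1},\dots,T_n^{\pm1}\rangle$ with a rational base point, and let $\psi$ be an $L$-morphism from $D$ to a twist of $S$. Suppose that $\psi^*\cP_\dR$ has a horizontal trivialization. Then $\psi_C$ realizes a map to $\cM_y$, whose period map is given by this trivialization. Moreover, $D_{\mathrm{pst}}$ is constant on $D(L)$, compatibly with the trivialization.
\end{pro}
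\begin{proof}
The local system on $D$ is horizontal de Rham. By the monodromy theorem for such representations \cite{Shi}, it becomes horizontal semistable over a finite extension of $L$. Thus it is associated with a constant $(\varphi,N,\Gal_L)$-module, whose de Rham part is the space of horizontal sections. It follows that the bundle $\cE$ is constant over $D_C$, compatibly with the trivialization of its fiber at $\infty$.
\end{proof}

Every rational point of a smooth variety has a basis of neighborhoods of this form. So $\WD_p$ is locally constant on $S^\rho_K(L)$. The same holds for $\WD_\ell$ with $\ell\neq p$, by \cite{Kis99}.

\subsection{Recollections on the boundary}\label{ss:boundary}
Let $z\in\overline S(L)$ be a boundary point. The boundary charts \cite[Ch.~12]{Pin90}, \cite[\S3]{Pin92} provide the following data.
\begin{itemize}
\item A normal subgroup $P_1$ of a rational parabolic $Q$, whose reductive quotient is part of a Shimura datum $(G_1,X_1)$ satisfying our conventions. We embed $G_1$ in a Levi of $Q$. Each $V$ has a $Q$-stable weight filtration, and $\mathrm{gr}_iV$ has weight $i$ for $(G_1,X_1)$.
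\item The center $U_1$ of the unipotent radical of $P_1$, and an open self-adjoint homogeneous cone $\Sigma\subset\Lie U_1(\mathbb R)$.
\item Local equations $q_1,\dots,q_r$ of the boundary, and linearly independent rational elements $N_1,\dots,N_r$ of $\overline\Sigma$ whose sum lies in $\Sigma$.
\item An $L$-point $z_1$ of $\Sh(G_1,X_1)$.
\end{itemize}
The fundamental group $\widehat{\Z}(1)^r\rtimes\Gal_L$ of the punctured formal neighborhood of $z$ acts on the Shimura tower, up to conjugation, by $(n,\sigma)\mapsto\exp(\sum n_iN_i)\rho_0(\sigma)$. Here $\rho_0$ takes values in $P_1(\Af)$ and lifts $\rho_{z_1}$.

\begin{lem}\label{lem:boundary}
Let $x_n\in S(L)$ converge to $z$.
\begin{enumerate}
\item For every prime $\ell$ and every $\sigma$, the class of $\rho_{x_n,\ell}(\sigma)$ in $G\git G$ converges to that of $\rho_{z_1,\ell}(\sigma)$.
\item Let $\ell\neq p$ and $n\gg0$. After conjugation by an element of a fixed compact set, $\rho_{x_n,\ell}$ takes values in $P_1(\Q_\ell)$, lifts $\rho_{z_1,\ell}$, and has monodromy operator
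\[
N_0+\sum_i v(q_i(x_n))N_i ,
\]
where $N_0$ is the monodromy operator of $\rho_{0,\ell}$. This operator is nonzero for $n\gg0$.
\end{enumerate}
\end{lem}
\begin{proof}
On a small enough polydisc around $z$, each finite level of the tower is described by the formal neighborhood, and $x_n$ gives the section defined by the Kummer cocycles of the $q_i(x_n)$. This proves (1). For $\ell\neq p$ a single polydisc works for all levels at $\ell$. Indeed, above some finite level the covers are $\ell$-group covers, and such covers of a punctured polydisc are geometrically of Kummer type. This gives the formula. The operator is eventually nonzero since the $N_i$ are linearly independent and $v(q_i(x_n))\to\infty$.
\end{proof}

\subsection{Limits of points}
\begin{lem}\label{lem:limits}
Let $x_n=(\tilde x_n,\rho_n)$ be $L$-points such that $\rho_n$ converges uniformly to $\rho_\infty$. After passing to a subsequence, one of the following holds.
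\begin{enumerate}[a)]
\item The $\tilde x_n$ converge to some $\tilde x_\infty$, and $x_\infty=(\tilde x_\infty,\rho_\infty)$ is an $L$-point. For all $\ell$ and $V$ we have $\WD_\ell(x_n,V)\cong\WD_\ell(x_\infty,V)$ for $n\gg0$.
\item The $x_n$ converge to a boundary point. For all $\ell\neq p$ the group $\rho_{n,\ell}(I_L)$ is infinite for $n\gg0$.
\end{enumerate}
\end{lem}
\begin{proof}
For any neat $K$, the images of the $\tilde x_n$ in $S_K$ are eventually defined over one finite extension $L'$, and $\overline S_K(L')$ is compact. In the interior case use a diagonal argument over $K$, and local constancy on $S_K^{\rho_\infty}(L)$. In the other case use Lemma \ref{lem:boundary}.
\end{proof}

\begin{cor}\label{cor:bad}
Let $x$ be an $L$-point and suppose that its $\ell$-adic monodromy operator $N$ is nonzero for some $\ell\neq p$. Then there is $g\in G(\Q_\ell)$ such that $\Ad(g^n)N\to0$, the $g^n\rho g^{-n}$ converge, and a subsequence of $g^nx$ converges to the boundary. In particular:
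\begin{enumerate}
\item if $x$ is good, then $\rho_\ell(I_L)$ is finite for every $\ell\neq p$;
\item if $S$ is proper, then every $L$-point is good.
\end{enumerate}
\end{cor}
\begin{proof}
The group $\rho_\ell(\Gal_L)$ normalizes the line $\Q_\ell N$, so it lies in the Jacobson--Morozov parabolic of $N$. Let $g$ be the value at $\ell$ of a Jacobson--Morozov cocharacter. Then $g^n\rho_\ell g^{-n}$ converges to the projection of $\rho_\ell$ to the Levi, which has finite image on inertia. This excludes case a) of Lemma \ref{lem:limits}. For (1), note that $g$ does not change the representations at the other primes.
\end{proof}

\section{Uniformization of small tubular neighborhoods}
Proposition \ref{pro:shimizu} concerns classical points. We need a version for all points, with a radius that is uniform up to the boundary.

\begin{pro}\label{pro:uniform}
There is an open neighborhood $\cF^\circ\subset|\cF|$ of the Hodge section with the following property. Let $\tilde x\in S_\infty(C')$ and let $m:D\to\cM_{\pi(\tilde x)}$ be a pointed map. If its period map lands in $g\cF^\circ$ for some $g\in G(\Qp)$, then $m$ is realized by a map $D\to S_{C'}$.
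\end{pro}
\begin{proof}
Cover $\overline S$ by finitely many affinoids $U$ on which $(\cP_\dR,\Fil)$ is trivial, with \'etale coordinates $z_1,\dots,z_d$ such that the boundary is $z_1\cdots z_r=0$. Let $\B_\epsilon$ be the polydisc of radius $\epsilon$. For small $\epsilon$, the substitutions $z_i\mapsto z_i(1+s_i)$ for $i\leq r$ and $z_i\mapsto z_i+s_i$ for $i>r$ define $e:U\times\B_\epsilon\to U$. After shrinking $\epsilon$, we may assume three things.
\begin{itemize}
\item The Taylor series of the connection converges, and identifies $e^*\cP_\dR$ with the pullback of $\cP_\dR$ from $U$.
\item The resulting map from $U\times\B_\epsilon$ to the bundle of filtrations of $\cP_\dR|_U$ is an open immersion. This uses the Kodaira--Spencer isomorphism.
\item The canonical section of $\cM$ over $U_\infty\times\{0\}$ extends to a section $\mathbf s$ over $U_\infty\times\B_\epsilon$. This holds because $\cM\to\cF$ is \'etale and $U_\infty\times\{0\}$ is the limit of these quasicompact spaces \cite[Proposition 11.23]{Et}.
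\end{itemize}
The extension $\mathbf s$ is unique, so over the interior it descends to level $K_p$.

We claim that there is $\epsilon'<\epsilon$ such that $e_x$ realizes $\mathbf s_x$ on $\B_{\epsilon'}$, for every interior $C'$-point $x$ of $U$. If $x$ is classical, this holds on the open polydisc of radius $\epsilon$. Indeed, that polydisc is a residue class of a torus inside $\B_\epsilon$, so Proposition \ref{pro:shimizu} applies, and lifts of a period map are unique.

Now let $U'\subset U\cap S$ be any affinoid. The maps $e$ and $\mathbf s$ give two $K_p$-torsors on $U'\times\B_\epsilon$, identified along $U'\times\{0\}$. At each finite level, their isomorphisms form a finite \'etale cover. The formal extension of the zero section is given by power series in $s$ with coefficients in $\cO(U')$. These satisfy the Cauchy inequalities at the classical points of $U'$, hence for the supremum norm. So they converge on $U'\times\B_{\epsilon'}$ for any $\epsilon'<\epsilon$, and the two torsors are isomorphic there. The two maps to $\Fl$, and the two trivializations of $\cP$, agree on the fibers over classical points. These fibers are dense, so they agree everywhere. This proves the claim.

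In the bundle of filtrations over $U$, the closure of the complement of $U\times\B_{\epsilon'}$ is compact and misses the Hodge section. Pull it back to $U_\infty$ and take its image in $|\cF|$. Let $\cF^\circ$ be the complement of these finitely many images. The claim gives the proposition for $g=1$.

For general $g$, let $\mathbb T$ be the $G(\Qp)$-torsor on $D$ given by the period map. The case $g=1$, applied to $g^{-1}\tilde x$, gives a reduction of $\mathbb T$ to $K_p$ and a $K_p$-equivariant map from it to $S_\infty$. Extend this to a $G(\Qp)$-equivariant map $\mathbb T\to S_\infty$. Restrict it to the reduction given by $m$, and divide by $K_p$. The resulting map realizes $m$, because Hecke correspondences preserve the connection.
\end{proof}

\section{A maximum principle}
\subsection{Approximation by finite maps}
A function on a limit of connected proper rigid spaces over $C'$ is constant. This follows from the primitive comparison theorem in degree $0$ \cite{Sch13}. The geometric fibers of $\overline S_\infty\to S_\infty^*$ are such limits. By v-descent, functions on any base change of $\overline S_\infty$ along a map to $S^*_\infty$ descend to the base. Applied to the sections of powers of $\omega$ pulled back from $\Fl$, this shows that $\pi$ factors through $S^*_\infty$.

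A \emph{standard polydisc} in $\Fl$ is a $G(\overline{\Q}_p)$-translate of the unit polydisc in the big cell. The interiors of these cover $|\Fl|$. The proof of the next lemma adapts the approximation of Hodge--Tate sections in \cite{Sch15}.

\begin{lem}\label{lem:finite}
Let $V$ be a standard polydisc and let $\tilde x\in|\pi^{-1}(V)|\subset|S^*_\infty|$. There is a tower of normal affinoids $U_i$ of pure dimension $d$, with finite surjective transition maps, such that:
\begin{enumerate}
\item $U_\infty=\varprojlim U_i$ is affinoid perfectoid, and the $\cO(U_i)$ have dense union in $\cO(U_\infty)$;
\item there is a map $U_\infty\to\pi^{-1}(V)$ whose image contains $\tilde x$;
\item the composite $z:U_\infty\to V$ is a uniform limit of finite maps $z_i:U_i\to V$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $V=\{|s_j|\leq|s_0|\}$, where $s_0,\dots,s_N$ is an integral basis of the sections of a very ample power of the anticanonical bundle. Their pullbacks are sections of some $\omega^k$ on $S^*_\infty$. Let $S^+$ be the limit of the normalizations of the relevant component of $S^*_{\overline{\Q}_p}$ in the finite extensions of its function field. Map it onto the component of $S^*_\infty$ containing $\tilde x$.

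The completed residue fields of $S^+$ are algebraically closed. So, locally on $S^+$, the $s_j$ agree with sections from a finite level up to an error of $|p|\max_j|s_j|$. By quasicompactness we obtain a finite normal cover $Y$, a projective model $\mathcal Y$ over a finite extension of $\Z_p$, and a line bundle $\mathcal L$ extending $\omega^k$, such that the $s_j$ define sections $\bar s_j$ generating $\mathcal L$ on the special fiber.

Thus $\mathcal L$ is semiample on both fibers. By Witaszek's theorem \cite[Theorem 1.2]{Wit}, it is semiample. Let $\mathcal Y\to\mathcal Y_0$ be the associated contraction. It has connected fibers, and it is an isomorphism on generic fibers since $\omega^k$ is ample on $Y$. The map $(\bar s_0:\dots:\bar s_N)$ is constant on its fibers. After perfection it therefore factors through a finite map on the special fiber of $\mathcal Y_0$. So the preimage of $V$ in $Y$ is an affinoid, and the perfection of its reduction is integral over the reduction of $V$.

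Take the component of this affinoid containing the image of $\tilde x$, and let the $U_i$ be its normalizations in the finite extensions of its function field. A $p$-completed absolute integral closure is perfectoid, which gives (1) and (2). We can therefore approximate the coordinates of $z$ by functions on the $U_i$. A close approximation has the same reduction as $z$, which is integral. Hence it is finite \cite[6.3.5]{BGR}.
\end{proof}

\subsection{The maximum principle}
\begin{thm}\label{thm:max}
Let $D$ be a closed disc over $C$. Let $D_\infty\to D$ be a $K_p$-torsor with an equivariant map to $\Fl$, and put $\cW=\overline S_\infty\times_\Fl D_\infty$. If $f$ is a function on $\cW$, then $|f|$ attains its maximum over the Gauss point of $D$.
\end{thm}
\begin{proof}
By the previous subsection we may replace $\overline S_\infty$ by $S^*_\infty$. For $\delta\in|D|$ let $u(\delta)$ be the maximum of $\log|f|$ over $\delta$. Since $|\cW|$ is compact, $u$ is upper semicontinuous. Let $M$ be its maximum, which we may assume finite, and suppose that it is not attained at the Gauss point. Then there is $\zeta$ with $u(\zeta)=M$ such that $u<M$ on the rest of the segment from $\zeta$ to the Gauss point. Choose $w\in\cW(C')$ over $\zeta$ with $\log|f(w)|=M$.

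Choose a standard polydisc $V$ whose interior contains the image of $w$, and an open subgroup $K_p'\subset K_p$ stabilizing $V$. Choose a small connected affinoid neighborhood $D'$ of $\zeta$. We may assume that the component of its preimage in $D_\infty/K'_p$ through $w$ lies over $V$. We may also assume that the outer boundary point $\zeta^+$ of $D'$ is the only boundary point on the segment above $\zeta$. By the Poisson formula \cite{BR} there is $\kappa>0$ such that
\begin{equation}\label{eq:poisson}
v(w)\leq\kappa\, v(\zeta^+)+(1-\kappa)\max v
\end{equation}
for every $v=\log|a|$ with $a\in\cO(D'_{C'})$. Here $w$ also denotes its image in $D'(C')$. The inequality then holds for maxima of positive multiples of such functions.

Let $D'_i$ be the normalizations of $D'$ in the finite extensions of its function field. Their limit $D'_\infty$ is affinoid perfectoid. It maps to $D_\infty$, through the image of $w$. The composite $z':D'_\infty\to V$ is a uniform limit of maps $z_i':D_i'\to V$. Take $U_i$ and $z_i$ from Lemma \ref{lem:finite}, and lift $w$ to
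\[
\cW'=U_\infty\times_VD'_\infty ,
\]
enlarging $C'$ if necessary. This is a Zariski closed subspace of the affinoid perfectoid $U_\infty\times D'_\infty$. Choose $c$ with $u(\zeta^+)\leq c<M$. Then there is a function $f'$ on some $U_j\times D_j'$ with $\log|f-f'|\leq c$ on $\cW'$.

For $i\gg j$ let $\cW_i\subset(U_i\times D'_i)_{C'}$ be the reduced subspace defined by
\[
z_i-z_i(w)=z_i'-z'_i(w).
\]
It contains $w$ and is finite over $D'_{C'}$. It is cut out by $d$ equations in a space of pure dimension $d+1$, so it is a curve, flat over $D'_{C'}$. Let $v_i(\delta)$ be the maximum of $\log|f'|$ on the fiber of $\cW_i$ over $\delta$. Then $v_i=\max_k\frac1k\log|a_k|$, where the $a_k$ are the coefficients of the characteristic polynomial of $f'$. So $v_i$ satisfies \eqref{eq:poisson}.

As $i$ grows, the preimage of $\cW_i$ lies in any given neighborhood of $|\cW'|$. By compactness, $\limsup_i\max v_i\leq M$ and $\limsup_i v_i(\zeta^+)\leq c$. On the other hand $v_i(w)\geq M$. This contradicts \eqref{eq:poisson}.
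\end{proof}

\section{Ordinary points}
Throughout this section $G_{\Qp}$ is quasi-split, with maximal torus and Borel subgroup $T\subset B$.

\subsection{The ordinary locus of the flag variety}
Let $\mu$ be the dominant cocharacter such that $y_0=\mu(\xi)^{-1}$ lies in $\Fl$. Then $\Fl=G/P_\mu$, and $y_0$ is rational over $L$. Let $\nu$ be the Galois average of $\mu$, and let $P=MU\supset B$ be the associated rational parabolic. The cocharacter $\mu$ is central in $M$, and the stabilizer of $y_0$ in $G(\Qp)$ is $P(\Qp)$. Fix a central element $\Phi=(n\nu)(p)\in M(\Qp)$, with $n>0$ sufficiently divisible. Conjugation by $\Phi$ contracts $U$.

The Harder--Narasimhan type of $\cE_y$ is at most $\nu$ \cite{CS}. We call $y$ \emph{ordinary} if it equals $\nu$, or equivalently if $\cE_y\cong\cE_{y_0}$. A point of $S$ is ordinary if its Hodge--Tate period is. If $\lambda$ is a regular dominant weight defined over $\Qp$, then $y$ is ordinary exactly when its type pairs with $\lambda$ to $\langle\lambda,\mu\rangle$.

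We have $\cF_{y_0}=G/P_\mu^-$, with Hodge point the identity coset. The Harder--Narasimhan parabolic of $\cE_{y_0}$ has fiber $P$. Its open orbit, the \emph{open cell}, is the unipotent radical $U_\mu\subset U$ of $P_\mu$. So $\Phi$ contracts the open cell to the Hodge point. The following is a case of the Hodge--Newton decomposition, compare \cite{CFS}.

\begin{lem}\label{lem:HN}
The admissible locus of $\cF_{y_0}$ lies in the open cell. The ordinary locus of $\Fl$ is the compact set $G(\Qp)y_0$.
\end{lem}
\begin{proof}
Let $z\in P\dot wP^-_\mu/P_\mu^-$ be admissible. The modification at $z$ inherits a reduction to $P$. In it the subbundle $\Lie U$ of the adjoint bundle has degree $\langle\chi,\mu-w\mu\rangle\geq0$, where $\chi$ is the sum of the roots in $U$. The adjoint bundle is trivial, so this degree is $0$. Hence $\mu-w\mu$ is a combination of coroots of $M$. These are orthogonal to $\mu$, and $w\mu$ has the same length as $\mu$. So $w\mu=\mu$, and $z$ is in the open cell.

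A subbundle of degree $0$ of a trivial bundle comes from a $\Qp$-subspace. So the reduction to $P$ is rational, and in a trivialization adapted to it the Hodge--Tate period is $y_0$. Every ordinary $y$ arises from such a $z$.
\end{proof}

\subsection{Ordinary points and special points}
Producing special points as fixed points of a Hecke operator at $p$ is a classical idea, used for exceptional groups in \cite{BST}.

\begin{pro}\label{pro:special}
Let $x$ be a good ordinary $L$-point. There is an $L$-point as in Lemma \ref{lem:CM} with the same Weil--Deligne representations for all $\ell$. In particular $x$ is compatible, pure and potentially crystalline.
\end{pro}
\begin{proof}
After a translation, $\pi(\tilde x)=y_0$. Since $\pi$ is Galois equivariant, $\rho_p$ takes values in $P(\Qp)$. So $\Phi^n\rho_p\Phi^{-n}$ converges to its projection to $M(\Qp)$. Apply Lemma \ref{lem:limits} to the points $\Phi^nx$. Case b) is excluded because $x$ is good. Replacing $x$ by the limit, we may assume that $\rho_p$ takes values in $M(\Qp)$.

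Now all the $\Phi^nx$ have the same $\rho$, and a subsequence converges to a point with period $y_0$. The Hodge filtration of each $\Phi^nx$ is defined by a central cocharacter of $M$, so it is fixed by the Newton cocharacter. Fix a neat level $K$ normalized by $\rho$, and choose a small neighborhood of the limit in $S^\rho_K$ as in Proposition \ref{pro:shimizu}. On it the Newton cocharacter is constant, and by Lemma \ref{lem:HN} the period map embeds it in the open cell. The Newton cocharacter splits the Harder--Narasimhan filtration, so it has only one fixed point in the open cell. Hence two of the $\Phi^nx$ have the same image in $S_K$.

After translating by a power of $\Phi$, we find that $\tilde x$ is fixed by $k\Phi^m$ for some $k\in K$ and $m>0$. The element $k_p$ fixes $y_0$, so it lies in a compact subgroup of $P(\Qp)$. Therefore the eigenvalues of $k\Phi^m$ on the tangent space $\Lie U_\mu$ have absolute value less than $1$.

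Write $\tilde x=[h,a]$. We get $\gamma\in G(\Q)$ fixing $h$, with no eigenvalue $1$ on the tangent space of $X$ at $h$. The Mumford--Tate group of $h$ commutes with $\gamma$, so its orbit through $h$ consists of fixed points of $\gamma$. This orbit is therefore discrete, and the group is a torus. Finally, the Hodge--Tate cocharacter of $\rho_p$ is $\mu^{\pm1}$. By the reciprocity law it is also $G(\Qp)$-conjugate to $\mu_h^{\pm1}$. So $\mu_h$ is defined over $L$.
\end{proof}

\subsection{Points of bounded ramification}
We use Kisin's functor $\mathfrak M$ on lattices in semistable representations \cite{Kis06}. The module $\varphi^*\mathfrak M\otimes\Ainf$ is the Breuil--Kisin--Fargues module of the lattice and its de Rham lattice $\Xi$; see \cite[\S4]{BMS} and \cite[Appendix F]{EG}.

\begin{lem}\label{lem:open}
Fix $L$ and $K_p$. The ordinary locus of $\Fl$ has an open neighborhood $\mathcal O$, stable under $K_p$ and $\Gal_L$, with the following property. If $L'/L$ is unramified and $x$ is an $L'$-point with $\rho_p(\Gal_{L'})\subset K_p$ and $\pi(\tilde x)\in\mathcal O$, then $x$ is ordinary.
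\end{lem}
\begin{proof}
Let $V$ be the representation over $\Qp$ whose highest weight $\lambda$ is the sum of the positive roots. Let $n=\dim V$, and let $\Lambda\subset V$ be a $K_p$-stable lattice. Put $h=2\langle\lambda,\mu\rangle$ and $y=\pi(\tilde x)$. After a Tate twist, we may assume that
\[
\xi^hV\otimes B^+_\dR\subset\Xi_y\subset V\otimes B_\dR^+ ,
\]
and that $\Xi_{y_0}$ contains the highest weight vector. Inertia acts on $D_{\mathrm{pst}}$ through a finite group of automorphisms of an isocrystal of rank $n$. Such groups have bounded order. So $V$ becomes semistable over a field whose ramification index is at most a constant $e$.

Let $\mathsf M\subset\Lambda\otimes\Ainf$ be the Breuil--Kisin--Fargues module, and let $\mathsf P$ be the matrix of a basis coming from $\mathfrak M$. Then $\varphi(\mathsf P)=\mathsf P\varphi(b)$, where $b$ is the matrix of Frobenius on $\mathfrak M$. Suppose that $x$ is not ordinary. Then all slopes are positive, so $b\varphi(b)\cdots\varphi^{n-1}(b)\equiv0$ modulo $(p,u)$. Hence the entries of $\mathsf P$ modulo $p$ have valuation at least $1/ep^n$. We show that this fails when $y$ is close to the ordinary locus.

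Put $\mathfrak t=[\varepsilon]-1$. An element $v\in\Lambda\otimes\Ainf$ lies in $\mathsf M$ if $\varphi^j(v)\in\Xi_y$ for all $j\geq0$. Indeed, $\mathfrak t^hv\in\mathsf M$, and its coordinates are divisible by every $\varphi^{-j}(\xi)^h$, hence by $\mathfrak t^h$ \cite[Lemma 3.23]{BMS}.

Choose $N$ such that $\varphi^{-N}(\mathfrak t)^h$ has valuation less than $1/ep^n$ modulo $p$. The cokernel of $\Ainf\to\prod_{j<N}\Ainf/\varphi^{-j}(\xi)^h$ is killed by some $p^c$. Suppose that $y$ is close to an ordinary point $y_1$. Then $\Xi_y=g\Xi_{y_1}$ with $g$ close to $1$ in $G(B^+_\dR/\xi^h)$. The lattice $\Xi_{y_1}$ contains a primitive vector $v_0\in\Lambda$. So $\Xi_y$ contains some $v_1\in v_0+p^{c+1}\Lambda\otimes\Ainf$, provided that the distance is below a bound independent of $x$. Choose $v\equiv v_0$ modulo $p$ with $v\equiv\varphi^{-j}(v_1)$ modulo $\varphi^{-j}(\xi)^h$ for all $j<N$. Then $\varphi^{-N}(\mathfrak t)^hv\in\mathsf M$, and its valuation modulo $p$ is less than $1/ep^n$. This is a contradiction.
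\end{proof}

\section{A disc from a point to the ordinary locus}
In this section $x=(\tilde x,\rho)$ is an $L$-point, and we assume the following.
\begin{enumerate}[(H1)]
\item There are a finite Galois extension $F/\Qp$ and a split reductive group $\cH$ over $O_F$, with generic fiber $H$, such that $\Res_{F/\Qp}H^\der\subset G_{\Qp}\subset\Res_{F/\Qp}H$.
\item The image of $\Gal_L$ in $\Gal(F/\Qp)$ meets the inertia subgroup trivially.
\item The representation $\rho_p$ is semistable, with values in $K_p=G(\Qp)\cap\cH(O_F)$.
\end{enumerate}
We choose a neat $K^p$ normalized by $\rho$, and write $S$ for the twist $S_K^\rho$. Let $A=O_L[[t]]$ with its $p$-adic topology. The Berkovich space of $A[1/p]$ consists of the open unit disc $\Delta$ and the Gauss point $\eta$.

\begin{thm}\label{thm:disc}
There is an $L$-morphism $\psi:\Spec A[1/p]\to S$ such that $\psi(0)=x$ and $\psi(\eta)$ is ordinary.
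\end{thm}

\subsection{Deforming the Breuil--Kisin module}
Let $k$ be the residue field of $L$, let $\mathfrak S=W(k)[[u]]$, and let $E$ be the Eisenstein polynomial of a uniformizer $\varpi$. Embed $\mathfrak S$ in $\Ainf$ by $u\mapsto[\varpi^\flat]$. Put $R=\mathfrak S\otimes_{\Z_p}O_F$, a regular semilocal ring of dimension two, with $\varphi$ acting trivially on $O_F$.

Kisin's functor gives an $\cH$-torsor on the punctured spectrum of $R$. It extends because $\cH$ is reductive, and it is trivial by Lang's theorem. So Frobenius is an element $b\in\cH(R[1/E])$. We also get a trivialization of the de Rham fiber of $x$ over $L$, as a $\Res_{F/\Qp}H$-torsor.

By (H2), for every embedding of $F$ the map $O_L\otimes O_F\to O_{LF}$ is surjective. So $E=E_1\cdots E_r$, where each $R/E_i$ is a discrete valuation ring. Along $E_i$, the element $b$ has position $\mu_i^{-1}$ for a dominant minuscule or central cocharacter $\mu_i$ of $\cH$. The modification along $E_1$ is a point of a flag variety over the fraction field of $R/E_1$. It extends over $R/E_1$ and lifts to $\cH(R)$. Repeating this for each $E_i$, and using normality of $R$ at the end, we get
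\[
b=k_0\,\mu_1(E_1)^{-1}k_1\cdots\mu_r(E_r)^{-1}k_r,\qquad k_i\in\cH(R).
\]
We deform this to
\[
b(t)=k_0\,\mu_1(E_1)^{-1}k_1h_1(t)\cdots\mu_r(E_r)^{-1}k_rh_r(t).
\]
Here each $h_i(t)$ is a product of root elements $x_\alpha(\beta t^n)$, with $\beta\in O_F$ and $n>0$. We put $\varphi(t)=t^p$.

Let $\widetilde\B$ be the perfectoid closed unit disc over $C$. Setting $t=[t^\flat]$ makes $b(t)$ a shtuka over $\widetilde\B$. This gives a torsor $\widetilde\B_\infty\to\widetilde\B$ with an equivariant map to $\Fl$ \cite[Proposition 2.5.1]{PR}. The $h_i$ lie in $\cH^\der$, so the induced family for the abelianization is constant. Hence we may take the structure group to be $K_p$, and compute in representations of $\Res_{F/\Qp}H$. At $t=0$ we recover the image $y$ of $x$. The torsor $\cP$ comes with a trivialization, which we call the \emph{standard frame}. In it the Hodge filtration $\Fil(t)$ is defined over $L[t]$.

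Let $\Lambda$ be the Weyl module of $\cH$ whose highest weight $\lambda$ is the sum of the positive roots. The operator $b^\natural(t)=\prod_iE_i^{\langle\lambda,\mu_i\rangle}\,b(t)$ preserves $\Lambda\otimes_{O_F} R[t]$. A point of $\widetilde\B$ is ordinary exactly when the isocrystal of $b^\natural\varphi$ has a slope $0$. This means that $b^\natural\varphi$ is not nilpotent modulo the Jacobson radical.

\begin{lem}\label{lem:generic}
The $h_i$ can be chosen so that the Gauss point of $\widetilde\B$ is ordinary.
\end{lem}
\begin{proof}
Let $k_F$ be the residue field of $F$. Choose $\bar h_i\in\cH^\der(\bar k\otimes k_F)$ such that the reductions of $k_i\bar h_i$ for $1\leq i<r$, and of $k_r\bar h_r\varphi(k_0)$, lie in the maximal torus. For this choice $b^\natural\varphi$ is conjugate to an operator preserving the highest weight line and invertible on it. So it is not nilpotent.

Write the $\bar h_i$ as products of elements $x_{\alpha_j}(\beta_jc_j)$, with $\beta_j\in O_F$ and $c_j\in\bar k$. Now regard the $c_j$ as variables. Non-nilpotence is implied by the nonvanishing of a nonzero polynomial in the $c_j$. This polynomial stays nonzero under $c_j=t^{n_j}$, if the $n_j$ increase fast enough.
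\end{proof}

\subsection{The period map of the deformation}
Put $b_n=b\,\varphi(b)\cdots\varphi^{n-1}(b)$ and
\[
Y(t)=\lim_n b_n(t)b_n(0)^{-1}.
\]
Consider a compact part of Fontaine's punctured disc lying beyond the divisor $\xi=0$, towards $[\varpi^\flat]=0$. On it the $\varphi^j(b)^{\pm1}$ are uniformly bounded, while the $n$-th difference is divisible by $t^{p^n}$. So the limit converges over the perfectoid open disc $\widetilde\Delta\subset\widetilde\B$. We have $b(t)\varphi(Y)=Yb(0)$. Thus $Y$ is an isomorphism $\cE_y\cong\cE_t$, and it defines $\widetilde\Delta\to\cM_y$.

On the fibers at $\infty$ this isomorphism is
\[
Z(t)=\lim_n Z_n(t)Z_n(0)^{-1},\qquad Z_n=\theta(\varphi(b_n)).
\]
This is a power series in $t$ over $L$, convergent on $\Delta$. So the period map $\Pi=Z^{-1}\Fil(t)$ is defined on $\Delta$, over $L$. The translates of $\widetilde\Delta\to\cM_y$ under $\Z_p(1)$ all lift $\Pi$ and agree at $0$, so they coincide. We obtain a pointed map
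\[
m:\Delta_C\longrightarrow\cM_y .
\]

In the standard frame, the connection with horizontal sections $Z$ is $\nabla=d-\Omega$, where
\[
\Omega=dZ\,Z^{-1}=\sum_{j\geq1}\Ad(Z_{j-1})\,\theta\big((\varphi^j)^*(db\,b^{-1})\big).
\]
Since the $\mu_i$ are minuscule, $E\,\Ad(b)$ and $E\,db\,b^{-1}$ are integral. For $j\geq1$ the element $\theta(\varphi^jE)$ is $p$ times a unit, and $(\varphi^j)^*dt=p^jt^{p^j-1}dt$. So the $j$-th term is integral and divisible by $t^{p^j-1}$. Therefore $\Omega$ has coefficients in $A$. Splitting the sum at $n$, the same estimate gives
\begin{equation}\label{eq:Zn}
\nabla Z_n=-Z_n\Omega_n,\qquad\text{with $\Omega_n$ integral over $A$.}
\end{equation}

The parallel transport from $t$ to $t+s$ is
\[
\tau(t,s)=\sum_n \frac{Z^{(n)}Z^{-1}}{n!}\,s^n .
\]
Its coefficients lie in $A[1/p]$. By the Dwork--Robba estimate \cite[IV.3]{DGS}, their Gauss norms grow at most polynomially in $n$. So for every $C'$-point $\delta$ of $\Spa A[1/p]$, the map
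\[
\Pi_\delta(s)=\tau(\delta,s)^{-1}\Fil(\delta+s)
\]
is defined for $|s|<1$. When $\delta\in\Delta$, it is the period map of $m$ with base point moved to $\delta$.

\begin{lem}\label{lem:cell}
If $\delta$ lies over $\eta$, then $\Pi_\delta$ lands in the open cell.
\end{lem}
\begin{proof}
Let $A_\eta$ be the completed localization of $A$ at $\varpi$, and let $Z_n^\natural$ be defined like $Z_n$, with $b^\natural$ in place of $b$. At any point over $\eta$, the $\varphi$-module $(\Lambda\otimes\Ainf,b^\natural\varphi)$ has a unit-root direct summand, and Frobenius is topologically nilpotent on the quotient. This summand gives the first step of the Harder--Narasimhan filtration of $\cE(\Lambda)$. Its fiber at $\infty$ is the limit of the images of the $Z_n^\natural$.

It follows that these images converge already in $\Lambda\otimes A_\eta$, to a direct summand $\mathcal U$. By Lemma \ref{lem:generic} and regularity of $\lambda$, the stabilizer of $\mathcal U$ at any point over $\eta$ is the Harder--Narasimhan parabolic. By \eqref{eq:Zn}, the image of each $Z_n^\natural$ is stable under $\nabla$, hence so is $\mathcal U$. Thus $\tau(\delta,s)$ carries $\mathcal U(\delta)$ to $\mathcal U(\delta+s)$. The point $\delta+s$ also lies over $\eta$. So by Lemma \ref{lem:HN}, $\Fil(\delta+s)$ is in the open orbit of the stabilizer of $\mathcal U(\delta+s)$. Apply $\tau(\delta,s)^{-1}$.
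\end{proof}

Let $\Delta_\infty\to\Delta_C$ be the $K_p$-torsor given by $m$, and put $\cW=\overline S_\infty\times_\Fl\Delta_\infty$.

\begin{lem}\label{lem:edge}
For every $\varrho<1$ there is $r<1$ with the following property. Let $(\tilde x',\tilde\delta)\in\cW(C')$, with $\tilde x'\in S_\infty$ and $|\delta|\geq r$. Then the restriction of $m$ to the disc $|t-\delta|\leq\varrho$, based at $\delta$, is realized at $\tilde x'$.
\end{lem}
\begin{proof}
Let $\mathcal T$ be the fiber product of $\Spa A[1/p]$ and $\widetilde\B_\infty$ over the closed unit disc. The space $|\mathcal T|$ is compact. The maps $\Pi_\delta$ combine into a map $\mathcal T\times\{|s|\leq\varrho\}\to\cF$. For $g\in G(\Qp)$, the set of points of $|\mathcal T|$ whose fiber is sent into $g\cF^\circ$ is open.

These open sets cover the locus $|t|=1$. Indeed, a point of this locus is ordinary, so its period can be translated to $y_0$. By Lemma \ref{lem:cell}, its fiber then goes to a bounded subset of the open cell, and a power of $\Phi$ moves this subset into $\cF^\circ$. By compactness, the open sets cover $|t|\geq r$ for some $r<1$. Now apply Proposition \ref{pro:uniform}.
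\end{proof}

\subsection{Analytic continuation}
\begin{proof}[Proof of Theorem \ref{thm:disc}]
The period map identifies the formal neighborhood of $x$ with that of the Hodge point of $\cF_y$, over $L$. So $\Pi$ defines a formal arc $\hat\psi:\mathrm{Spf}\,L[[t]]\to S$. It comes with an isomorphism of filtered connections between $\hat\psi^*\cP_\dR$ and the standard frame with $(\nabla,\Fil(t))$.

\emph{Step 1: Taylor coefficients as functions on $\cW$.} Let $f\in H^0(\overline S,V_\dR)$. In the standard frame, $f$ is a vector-valued function on $\overline S_\infty\times_\Fl\widetilde\B_\infty$. This space is quasicompact, so $f$ has a finite supremum norm $\|f\|$. In particular $|f|\leq\|f\|$ on $\cW$.

By Kodaira--Spencer, $\Omega^1_{\overline S}(\log)\subset\mathfrak g^\vee_\dR$. So the iterated derivatives $\nabla^jf$ are sections of $(V\otimes\mathfrak g^{\vee\otimes j})_\dR$, and they also define functions on $\cW$. Lift the Kodaira--Spencer class of $(\nabla,\Fil(t))$ to an element $\kappa\in\mathfrak g\otimes A[1/p]$. Let $\psi'$ be any arc in $S$ along which $\cP_\dR$ is identified with $(\nabla,\Fil(t))$, near some point of $\Delta$. Then
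\[
\frac{d}{dt}\,\psi'^*f=\Omega\,\psi'^*f+\langle\psi'^*\nabla f,\kappa\rangle .
\]
Iterating, we get
\[
\frac1{N!}\frac{d^N}{dt^N}\,\psi'^*f=\sum_{j\leq N}c_{N,j}(t)\,\psi'^*\nabla^jf ,
\]
where the $c_{N,j}$ are matrices over $A[1/p]$ that do not depend on $\psi'$. Define the function $f_N=\sum_jc_{N,j}\nabla^jf$ on $\cW$. Its value at $(x,0)$ is the $N$-th Taylor coefficient of $\hat\psi^*f$.

\emph{Step 2: the bound.} Fix $\varrho<1$, and take $r$ from Lemma \ref{lem:edge}. The realizations given by that lemma stay in $\cW$. So the Cauchy inequalities give $|f_N|\leq\|f\|\varrho^{-N}$ at the points of $\cW$ over $|t|=r$ that do not lie over the boundary of $\overline S$.

Choose a section $f_0$ of a power of $\omega$ which vanishes on the boundary but not at $x$. Every power of $\omega$ is a subbundle of some $V_\dR$, and is trivialized along $\Fil(t)$ over $L[t]$. So $f_0$ is a bounded function on $\cW$. Apply Theorem \ref{thm:max}, on the disc $|t|\leq r$, to $f_0$ times the $n$-th power of a coordinate of $f_N$. We get
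\[
|f_0(x,0)|\,|f_N(x,0)|^n\leq\|f_0\|\,(\|f\|\varrho^{-N})^n .
\]
Let $n\to\infty$ and then $\varrho\to1$. We find $|f_N(x,0)|\leq\|f\|$ for all $N$. If $f$ is defined over $L$, this says that $\hat\psi^*f$ has coordinates in $A[1/p]$.

\emph{Step 3: the morphism.} Apply Step 2 to sections of a power of $\omega$ that embed $S^*$. Since $A[1/p]$ is a principal ideal domain, $\hat\psi$ comes from a morphism $\psi:\Spec A[1/p]\to S^*$. The generic point goes to $S$, so over $\Delta$ the morphism lifts to $\overline S$.

Let $V$ be faithful. For large $k$ the sections of $V_\dR\otimes\omega^k$ generate the fiber at $x$. Applying Step 2 to them, we see that the formal isomorphism between $\psi^*V_\dR$ and the standard frame is meromorphic on $\Delta$. It is horizontal. One of the two connections has no poles, and the other has logarithmic poles with nilpotent residues. By uniqueness of the canonical extension, the isomorphism is regular and the residues vanish. At a point mapping to the boundary, the residue would be a positive combination of the $N_i$, which is nonzero. So $\psi$ lands in $S$.

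\emph{Step 4: the Gauss point.} By Step 3, $\psi^*\cP_\dR$ has a horizontal trivialization on $\Delta$, with period map $\Pi$. For a classical point $a\neq0$ of $\Delta$, the circle $|t-a|=|a|$ contains $0$ and the Gauss point $\zeta$ of radius $|a|$. By Proposition \ref{pro:shimizu} and uniqueness of lifts, $\psi$ realizes $m$ on this circle. So $\psi(\zeta)$ and $\zeta$ have the same image in $|\Fl|/K_p$. Let $|a|\to1$. By continuity and Lemma \ref{lem:generic}, $\psi(\eta)$ is ordinary.
\end{proof}

\section{Independence of $\ell$}
\subsection{From a disc to a curve}
\begin{pro}\label{pro:curve}
Assume (H1)--(H3), and that the boundary of $S^*$ has codimension at least two. Then there are:
\begin{itemize}
\item a smooth affine $p$-adic formal curve $\cC$ over $O_L$, with connected special fiber $\cC_s$ and a section $0$;
\item a smooth projective curve $Y$ over $L$ containing the generic fiber $\cC_\eta$ as an affinoid open;
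\item a morphism $Y\to S$ sending $0$ to $x$;
\item a dense open $\cC_s^\circ\subset\cC_s$;
\end{itemize}
such that for $L'/L$ unramified, every point of $\cC(O_{L'})$ reducing into $\cC_s^\circ$ maps to an ordinary point.
\end{pro}
\begin{proof}
Take $\psi$ from Theorem \ref{thm:disc} and $\mathcal O$ from Lemma \ref{lem:open}. The preimage of $\mathcal O$ in $|S|$ is an open neighborhood of $\psi(\eta)$. So it contains a set $\{|a_1|\leq1,\dots,|a_n|\leq1\}$ containing $\psi(\eta)$, where the $a_j$ are regular functions on an affine open $S_0\subset S$. There is $h\in A\setminus\varpi A$ such that $\psi$ maps $\Spec A[1/ph]$ to $S_0$ and $\psi^*a_j\in A[1/h]$.

By Popescu's theorem \cite{Pop}, $A$ is a filtered colimit of smooth $O_L$-algebras. So $\psi$, $h$ and these conditions descend to a smooth affine $O_L$-scheme with a section. The function $h$ is nonzero on the component of the special fiber through this section. Choose \'etale coordinates vanishing along the section, and a monomial curve on which $h$ is nonzero modulo $\varpi$. We obtain a smooth affine curve $\cC'$ over $O_L$ with a section, and a map $\psi':\cC'_L\to S$. Let $\cC$ be its completion, shrunk so that $\cC_s$ is connected, and let $\cC^\circ_s=\{h\neq0\}$. The tube of $\cC_s^\circ$ maps into the preimage of $\mathcal O$. This remains true after a small perturbation of $\psi'$ on $\cC_\eta$, and by Lemma \ref{lem:open} it gives the last assertion.

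We now perturb $\psi'$ so that it extends to a complete curve. Let $Y_0$ be the smooth compactification of $\cC'_L$, and fix a sufficiently ample power $\omega^k$. The local ring of $\cC'$ at the reduction of $0$ becomes a principal ideal domain after inverting $p$. So, after shrinking $\cC'$, the bundle $\psi'^*(\Omega^1_S\otimes\omega^k)$ is free. Then there are $F_1,\dots,F_d\in H^0(S^*,\omega^k)\otimes\cO(\cC'_L)$ that vanish on the graph of $\psi'$ and generate its conormal bundle. View them as sections of a very ample bundle on $S^*\times Y_0$, and add small general sections vanishing at $(x,0)$.

The common zero locus is now a projective curve. It misses $(S^*\setminus S)\times Y_0$, which has dimension less than $d$. By the implicit function theorem, it contains the graph of a small perturbation of $\psi'|_{\cC_\eta}$ sending $0$ to $x$. Let $Y$ be the normalization of the component containing this graph.
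\end{proof}

\subsection{Good points}
\begin{thm}\label{thm:good}
Every good $L$-point is compatible and potentially crystalline, and its Weil--Deligne representations are pure.
\end{thm}
\begin{proof}
If $G$ is a torus this is Lemma \ref{lem:CM}, so we assume that it is not. For fixed $w$ and a Frobenius element $w_0$, the traces of $ww_0^n$ satisfy a linear recurrence with nonzero characteristic roots. So it suffices to treat those $w$ whose degree $f$ over $\mathbb F_p$ is positive. Fix such a $w$, and two primes $\ell,\ell'\neq p$, possibly equal.

\emph{Step 1: reduction to (H1)--(H3).} Choose a finite Galois extension $F_1/\Qp$ splitting $G$, such that $\rho_p(\Gal_L)$ lies in a hyperspecial subgroup of $G(F_1)$ \cite[Lemma 2.4]{Lar}. We may take $F_1\neq\Qp$. Let $F$ be the compositum of $F_1$ with the unramified extension of $\Qp$ of degree $f[F_1:\Qp]$. If a power $w^a$ acts on $F$ through inertia, then $[F_1:\Qp]$ divides $a$, so $w^a$ acts trivially.

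Choose a totally real field $\mathbf F$ with $\mathbf F\otimes\Qp=F$. As in the trick of Piatetski-Shapiro, put
\[
G'=G\cdot\Res_{\mathbf F/\Q}G^\der_{\mathbf F}\subset\Res_{\mathbf F/\Q}G_{\mathbf F}.
\]
This is part of a Shimura datum satisfying our conventions, which receives a map from $(G,X)$. The map $G\git G\to G'\git G'$ is injective on geometric points. Every irreducible representation of $G$ extends to $G'$. So we may replace $G$ by $G'$. Then (H1) holds. Since $\mathbf F\neq\Q$, the adjoint group has no factor $\mathrm{PGL}_{2,\Q}$, and the boundary of $S^*$ has codimension at least two \cite{BB}.

Choose a neat $K^p$ normalized by $\rho$, whose components at $\ell$ and $\ell'$ are pro-$\ell$ and pro-$\ell'$. Let $I'\subset I_L$ be a small open subgroup, normal in $\Gal_L$. Replace $L$ by the finite extension whose Galois group is generated by $I'$ and $w$. Now $w$ is a Frobenius element, and (H2) and (H3) hold. By Corollary \ref{cor:bad}, we may also assume that $\rho_\ell$ and $\rho_{\ell'}$ are unramified. Take $\cC$ and $Y$ from Proposition \ref{pro:curve}.

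\emph{Step 2: the primes $\ell\neq p$.} Modulo the pro-$\ell$ group $K_\ell$, the $\ell$-adic local system on $\cC_\eta$ is pulled back from the unramified representation $\rho_\ell$. So it is tamely ramified along $\cC_s$. By Abhyankar's lemma, its inertia group along $\cC_s$ is the image of the inertia group of the section $0$, which is trivial. By purity of the branch locus, it extends to $\cC$. We get a lisse sheaf on $\cC_s$ whose Frobenius at the reduction of $0$ is $\rho_\ell(w)$. The same holds for $\ell'$.

Each closed point of $\cC_s^\circ$ lifts over an unramified extension with the same residue field. The lift is ordinary and good. By Proposition \ref{pro:special}, the Frobenius classes of the two sheaves at such a point are equal, rational and pure.

Fix isomorphisms of $\overline{\Q}_\ell$ and $\overline{\Q}_{\ell'}$ with $\mathbb C$, and a representation $V$. Two lisse sheaves on a curve that are compatible on a dense open are compatible at every point \cite[Th\'eor\`eme 9.8]{Del73}. A lisse sheaf that is pure on a dense open is pure at every point \cite[1.8.10]{Del80}. Hence $c_\ell(x,w)$ and $c_{\ell'}(x,w)$ agree in $(G\git G)(\mathbb C)$, and are pure. This holds for all choices of isomorphisms, so the common class is rational.

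\emph{Step 3: the prime $p$.} We use two results.
\begin{itemize}
\item By Diao--Moon--Yao \cite{DMY}, a de Rham local system on a smooth projective curve over a $p$-adic field becomes semistable on a finite cover. It is then associated with an $F$-isocrystal on the logarithmic special fiber of a semistable model.
\item By Guo--Yang \cite[Theorem 1.1 and the remark following it]{GY}, a local system on $\cC_\eta$ is crystalline if it is so at all classical points reducing into a Zariski dense subset of $\cC_s$.
\end{itemize}
Apply the first result to $Y$, and refine the semistable model so that it maps to a model of $Y$ containing $\cC$. Let $Y'_s$ be a component of its special fiber dominating $\cC_s$. On a dense open of $Y'_s$ we obtain overconvergent $F$-isocrystals, which compute the Newton polygons at the classical points above it. These polygons are generically constant, and by Proposition \ref{pro:curve} their generic value is ordinary.

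So, after shrinking $\cC^\circ_s$, all classical points reducing into it are ordinary. They are unramified at $\ell$. By Proposition \ref{pro:special}, their $\WD_p$ is unramified with zero monodromy, so they are crystalline. By the second result, the local system is crystalline on $\cC_\eta$. In particular $x$ is crystalline.

Let $\mathcal D$ be the convergent $F$-isocrystal on $\cC_s$ attached to a representation $V$. Its pullback to a dense open of $Y'_s$ is overconvergent. The map $Y'_s\to\cC_s$ is generically the composite of a power of Frobenius and a finite \'etale map. So, on a dense open, $\mathcal D$ is a direct summand of an overconvergent $F$-isocrystal. By Kedlaya's full faithfulness and extension theorems \cite[\S5]{Ked}, $\mathcal D$ is overconvergent on $\cC_s$.

By Proposition \ref{pro:special}, $\mathcal D$ is compatible with the $\ell$-adic sheaf on $\cC_s^\circ$. That sheaf has a crystalline companion on $\cC_s$, by Abe's theorem \cite{Abe}. By the Chebotarev theorem of loc.\ cit., the companion and $\mathcal D$ have the same semisimplification on $\cC^\circ_s$, hence on $\cC_s$. Comparing Frobenius at the reduction of $0$ gives $c_p(x,w)=c_\ell(x,w)$.
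\end{proof}

\subsection{Points that degenerate}
\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
By Theorem \ref{thm:good} we may assume that $x$ is not good. Fix $\ell\neq p$ and take $g\in G(\Q_\ell)$ from Corollary \ref{cor:bad}. The limit of the $g^n\rho g^{-n}$ has the same eigenvalues as $\rho$. So its image is small, and lies in a small compact open subgroup $K'$. Thus a subsequence of the points $x_n=g^nx$ lies in $S_{K'}(L)$ and converges to a boundary point $z\in\overline S_{K'}(L)$. We use the notation of \S\ref{ss:boundary}.

The monodromy operator of $x_n$ at $\ell$ tends to $0$. By Lemma \ref{lem:boundary}, $N_0$ is then an $\ell$-adic limit of combinations of the $N_i$. So $N_0\in\Lie U_1(\Q_\ell)$, and $z_1$ is good. By Theorem \ref{thm:good}, $z_1$ is compatible and pure.

The representations of the $x_n$ are all conjugate to $\rho$. By Lemma \ref{lem:boundary}(1), $x$ and $z_1$ therefore have the same semisimplified Galois representations, for every prime and every $V$. The functors $\WD$ are exact, so $x$ is compatible. This proves Theorem \ref{thm:A}.

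Let $V$ be irreducible of weight $k$. For $n\gg0$, the representation $\rho_{x_n,\ell}$ preserves the weight filtration of $V$, and $\mathrm{gr}_iV$ is pure of weight $i$. Its monodromy operator is
\[
N=N_0+\sum_iv(q_i(x_n))N_i\in\Lie U_1(\Q_\ell).
\]
We must show that $N^j:\mathrm{gr}_{k+j}V\to\mathrm{gr}_{k-j}V$ is bijective for all $j$. This property holds for the elements of $\Sigma$, since they define nilpotent orbits \cite{AMRT}. It is invariant under the Levi of $Q$. The complex orbit of $\Sigma$ consists of the invertible elements of the Jordan algebra $\Lie U_1(\mathbb C)$, and it contains the tube domain $\Sigma+i\,\Lie U_1(\mathbb R)$ \cite{FK}.

Embed $\Q_\ell$ in $\mathbb C$. The sum of the $N_i$ lies in $\Sigma$, and all the $v(q_i(x_n))$ tend to infinity. So the real part of $N$ lies in $\Sigma$ for $n\gg0$. Hence $\WD_\ell(x,V)\cong\WD_\ell(x_n,V)$ is pure. Finally, the Frobenius-semisimplification of a pure representation is determined by its traces \cite[Lemma 1.4]{TY}. This proves Theorem \ref{thm:B}.
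\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $\rho_{x,\ell}$ is unramified for one $\ell\neq p$, then $x$ is good. By Corollary \ref{cor:bad} and Theorem \ref{thm:good}, all its Weil--Deligne representations have zero monodromy operator. Inertia acts on them through finite groups, with the traces of the trivial representation by Theorem \ref{thm:A}. So it acts trivially.

If $S_K$ is proper, every point is good by Corollary \ref{cor:bad}. If moreover $K$ is small at $\ell\neq p$, its projection to $G(\Q_\ell)$ is torsion free. So $\rho_{x,\ell}$ is unramified.
\end{proof}

\end{document}
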